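\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Slice links are ribbon modulo finite type invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Slice-Ribbon Conjecture for links modulo finite type invariants: for every $k$, a topologically slice link is $C_k$-equivalent to a ribbon link. The smooth version holds for cobordisms of any genus in any thickened $3$-manifold. A slice link in a thickened surface is $C_k$-equivalent to one whose concordance to the unlink is both ribbon and descent, in the sense of Rushworth.

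As an application we answer a question of Eisermann. The divisibility and the congruence that he found for the Jones polynomial of a ribbon link hold for every topologically slice link. More generally, the order of vanishing of the Jones polynomial at $t=-1$ bounds the Euler characteristic of every smooth surface, without closed components, that a link bounds in the $4$-ball.
\end{abstract}

\maketitle

\section{Introduction}

A link cobordism may be simple as an abstract surface, and it may be simply embedded. This paper asks whether quantum invariants can detect a gap between these two kinds of simplicity. We prove that finite type invariants cannot. We then deduce that the ribbon obstruction carried by the Jones polynomial is in fact a slice obstruction.

A link in $S^3$ is \emph{slice} if it bounds disjoint smooth discs in $B^4$, and \emph{topologically slice} if it bounds disjoint locally flat discs. It is \emph{ribbon} if it bounds smooth discs on which the radius has no interior local maximum. The following is the version for links of a question of Fox.

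\begin{conjecture*}[Slice-Ribbon]
Every slice link is ribbon.
\end{conjecture*}

Rushworth \cite{Rus} studies an analogue for links in thickened surfaces. There a concordance lies in $M\times I$ for some $3$-manifold $M$, and $M$ supplies a further measure of complexity. He calls a concordance \emph{descent} if $M$ has a Morse function whose level surfaces never exceed the larger of the genera at the two ends. His approach, modelled on a standard approach to the conjecture above, is to look for an invariant that obstructs simple concordances without obstructing all of them.

For classical links there is a well-known candidate for such an invariant. Let $J(L)\in\Z[q^{\pm1}]$ be the Jones polynomial, normalised so that the unlink of $n$ components has value $(q+q^{-1})^n$; thus $t=q^2$. For a knot $K$ let $\det K$ be the signed determinant, the value of $J(K)/(q+q^{-1})$ at $q=i$. Eisermann \cite{Eis} proved that if $L=K_1\cup\dots\cup K_n$ is ribbon then
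\begin{equation}\label{eq:E1}
(q+q^{-1})^n \ \text{ divides }\ J(L),
\end{equation}
\begin{equation}\label{eq:E2}
\left.\frac{J(L)}{(q+q^{-1})^n}\right|_{q=i}\equiv \det K_1\cdots\det K_n \pmod{32}.
\end{equation}
His proof takes place in dimension three and depends on the ribbon singularities. He asked whether the conclusions hold for slice links \cite[Section 7]{Eis}; a single failure would disprove the conjecture. Suzuki \cite{Suz1,Suz2} later found divisibility conditions for the coloured Jones polynomials of ribbon links, and Carrega and Martelli \cite{CM} extended \eqref{eq:E1} to ribbon surfaces in $4$-dimensional handlebodies.

We state our main result using the $C_k$-equivalence of Goussarov and Habiro \cite{Gus,Hab}. Links that are $C_k$-equivalent share all finite type invariants of degree less than $k$, with values in any abelian group.

\begin{theoremA}
Let $k\geq1$.
\begin{enumerate}[label=\textup{(\roman*)}]
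\item Every topologically slice link in $S^3$ is $C_k$-equivalent to a ribbon link.
\item If a link in $S^3$ bounds a smooth surface $S\subset B^4$ without closed components, then it is $C_k$-equivalent to a link that bounds a ribbon surface homeomorphic to $S$.
\item If links $L_0$ and $L_1$ in an oriented $3$-manifold $Y$ are concordant in $Y\times I$, then $L_0$ is $C_k$-equivalent to a link that is ribbon concordant to $L_1$.
\item Every slice link in a thickened closed connected surface is $C_k$-equivalent, in that thickened surface, to a link that has a ribbon and descent concordance to the unlink.
\end{enumerate}
\end{theoremA}

This combines Theorems \ref{thm:cob}, \ref{thm:top} and \ref{thm:virtual}. Thus no equation, congruence or inequality among finitely many finite type invariants holds for all ribbon links and fails for a slice link.

The behaviour of $J$ at $q=i$ is not governed by finite type invariants directly, since these see only the expansion at $t=1$. However, $t=-1$ is $2$-adically close to $t=1$, and this allows us to let $k$ tend to infinity.

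\begin{theoremB}
Every topologically slice link satisfies \eqref{eq:E1} and \eqref{eq:E2}. If a link $L$ bounds a smooth surface $S\subset B^4$ without closed components, orientable or not, and $\chi(S)>0$, then $(q+q^{-1})^{\chi(S)}$ divides $J(L)$.
\end{theoremB}

So Eisermann's conditions cannot refute the Slice-Ribbon Conjecture, but they do obstruct sliceness, even in the topological category. The same holds for the part of Suzuki's conditions that concerns roots of unity of prime power order (Section \ref{sub:examples}).

For knots in $S^3$, part (i) of Theorem A is due to Ng \cite{Ng}, who showed that every knot of Arf invariant zero shares its invariants up to any given degree with a ribbon knot. That theorem also determines the finite type concordance invariants of knots. For links the corresponding problem involves the higher-order Arf invariants of Conant, Schneiderman and Teichner \cite{CST1,CST2}, and our proof avoids it. The equivalence relation generated by concordance and $C_k$-equivalence was introduced by Meilhan and Yasuhara \cite{MY}, and was identified with a Whitney tower filtration in \cite{CST2}. We use that identification to pass from smooth to locally flat discs.

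The new step is that a ribbon concordance can be undone, up to $C_k$-equivalence, by a further ribbon concordance \emph{in the same direction} (Theorem \ref{thm:reverse}). We localise the concordance to a string link $\Phi$, which has two known inverses. Its mirror image $\overline\Phi$ is an inverse up to concordance, and Habiro provides an inverse $G$ up to $C_k$-equivalence. The product $\overline\Phi\,\overline G\,G$ turns out to be a ribbon string link that is $C_k$-equivalent to $G$.

We do not settle the Slice-Ribbon Conjecture itself. Our methods also leave the following open.

\begin{question}
Do Suzuki's divisibility conditions hold for slice links at roots of unity whose order is not a prime power?
\end{question}

\begin{question}
Does the bound on $\chi(S)$ in Theorem B hold for all locally flat surfaces?
\end{question}

Section \ref{sec:cob} collects what we need about $C_k$-equivalence and cobordism. Theorem A is proved in Section \ref{sec:reverse}, and Theorem B in Section \ref{sec:jones}. Everything is smooth unless we say otherwise.

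\section{Cobordism of links}\label{sec:cob}

Here we fix our conventions and state the results of Habiro and of Kawauchi, Shibuya and Suzuki on which the argument rests.

\subsection{Links and string links}

Let $Y$ be an oriented $3$-manifold. A \emph{link} is a closed oriented $1$-manifold in the interior of $Y$, up to isotopy. A \emph{$C_k$-move} is surgery along a simple tree clasper with $k+1$ leaves \cite{Hab}. We write $L\sim_k L'$ if $L$ and $L'$ are related by $C_k$-moves and isotopies, and use the same notation for tangles. The following properties will suffice.

\begin{enumerate}[label=(C\arabic*)]
\item A $C_1$-move is a crossing change.
\item A $C_k$-move is supported in an arbitrarily thin neighbourhood of a tree that meets the link only in its univalent vertices. The mirror image of a $C_k$-move is a $C_k$-move.
\item If $L\sim_kL'$, then $v(L)=v(L')$ for every finite type invariant $v$ of degree less than $k$ \cite[Section 6]{Hab}.
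\end{enumerate}

\begin{definition}[String link]
Let $F$ be a compact connected oriented surface with interior marked points $p_1,\dots,p_r$. A \emph{string link} in $F\times I$ is a union of $r$ disjoint arcs, the $j$-th joining $(p_j,0)$ to $(p_j,1)$, up to isotopy relative to the boundary. Stacking $T'$ on top of $T$ gives the product $TT'$, whose unit is the trivial string link $\one$. The reflection of $T$ in $F\times\{\frac12\}$ is denoted $\overline T$.
\end{definition}

We have $\overline{TT'}=\overline{T'}\,\overline T$. The relation $\sim_k$ is compatible with products and, by (C2), with reflection.

\begin{theorem}[{\cite[Theorem 5.4]{Hab}}]\label{thm:habiro}
Let $T\subset F\times I$ be a string link obtained from $\one$ by crossing changes. For every $k$ there is a string link $G\subset F\times I$ with $TG\sim_k\one\sim_k GT$.
\end{theorem}

\subsection{Cobordism}

A \emph{cobordism} from $L$ to $L_1$ is a compact surface $S\subset Y\times I$ with boundary $L\times\{0\}\cup L_1\times\{1\}$. We allow $L_1$ to be empty, and $S$ to be non-orientable or to disregard the orientations of its ends. A \emph{concordance} is an oriented cobordism made of annuli, each meeting both ends. A generic cobordism is described by a movie of isotopies, births, saddles and deaths.

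\begin{definition}[Ribbon concordance]
We write $L'\geq L$, and say that $L'$ is \emph{ribbon concordant} to $L$, if there is a concordance from $L'$ to $L$ without births \cite{Gor}. Equivalently, there is a concordance from $L$ to $L'$ without deaths. The same definition applies to string links, with concordances that are products near the endpoints. A \emph{ribbon surface} is a cobordism to the empty link without births.
\end{definition}

The relation $\geq$ is transitive, and for string links it is compatible with products and with reflection.

We use the usual normal form for cobordisms \cite{KSS}, which holds in any $Y$ by general position. Without creating critical points, a movie from $L$ can be rearranged into three stages. First an unlink $O$ is born, bounding disjoint discs in the complement of $L$. Next, surgery is performed along a family of disjoint bands. Last come the deaths. In particular,
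\begin{equation}\label{eq:forest}
\parbox{0.85\textwidth}{$L'\geq L$ if and only if $L'$ is obtained from some $L\sqcup O$ by surgery along bands that join each component of $O$ to $L$ by a unique path.}
\end{equation}
The bands may pass through the discs bounded by $O$.

\begin{lemma}\label{lem:split}
Let $S$ be a cobordism from $L$ to $L_1$, every component of which meets $L$. Then there is a link $L'\geq L$, and a cobordism from $L'$ to $L_1$ that is homeomorphic to $S$ and has no births.
\end{lemma}

\begin{proof}
Put $S$ in normal form. Consider the graph with one vertex for $L$, one vertex for each component of $O$, and one edge for each band. It is connected, because every component of $S$ meets $L$. Perform the surgeries of a spanning tree first, and call the result $L'$. Then $L'\geq L$ by \eqref{eq:forest}. The part of $S$ before $L'$ is a collar of $L$, and the part after $L'$ has only saddles and deaths.
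\end{proof}

\section{Reversing a ribbon concordance}\label{sec:reverse}

We first treat string links, and then pass to links in a $3$-manifold, to locally flat discs, and to links in thickened surfaces.

\subsection{String links}

The next lemma is the string link form of the fact that the sum of a knot and its reversed mirror image is ribbon; compare \cite{HL}.

\begin{lemma}\label{lem:mirror}
Every string link $T\subset F\times I$ satisfies $T\overline T\geq\one$.
\end{lemma}

\begin{proof}
Arrange that $T$ is vertical near its ends and that the height $h\colon T\to I$ is a Morse function with distinct critical values. For $\epsilon\leq s\leq1$ let $D_s$ be the double of $T\cap(F\times[0,s])$ along the level $s$, rescaled to lie in $F\times I$. Then $D_\epsilon=\one$ for small $\epsilon$, and $D_1=T\overline T$.

As $s$ passes a local minimum of $h$, a small circle is born in $D_s$. As $s$ passes a local maximum, $D_s$ changes by a saddle. There are no deaths. The surface traced out is the double of
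\[
\{(x,s)\in T\times[\epsilon,1] : h(x)\leq s\}
\]
along the curves $h(x)=s$. Each strand of $T$ contributes a disc doubled along one boundary arc, which is again a disc. So the movie is a concordance.
\end{proof}

\begin{proposition}\label{prop:inverse}
Let $\Phi\subset F\times I$ be a string link with $\Phi\geq\one$. For every $k$ there is a string link $\Psi\geq\one$ with $\Phi\Psi\sim_k\one$.
\end{proposition}

\begin{proof}
Present $\Phi$ as in \eqref{eq:forest}. Crossing changes pull the bands out of the discs, and the discs and bands can then be retracted onto $\one$. So Theorem \ref{thm:habiro} gives $G$ with $\Phi G\sim_k\one\sim_kG\Phi$. Set
\[
\Psi=\overline\Phi\,\overline G\,G .
\]
Reflecting $\Phi\geq\one$ gives $\overline\Phi\geq\one$, and Lemma \ref{lem:mirror} applied to $\overline G$ gives $\overline G\,G\geq\one$. Hence $\Psi\geq\one$. Reflecting $G\Phi\sim_k\one$ gives $\overline\Phi\,\overline G\sim_k\one$, and therefore
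\[
\Phi\Psi=\Phi\,(\overline\Phi\,\overline G)\,G\sim_k\Phi G\sim_k\one. \qedhere
\]
\end{proof}

\subsection{Links in a $3$-manifold}

We may assume that $Y$ is connected, by treating its components separately.

\begin{lemma}\label{lem:local}
Let $L'\geq L$ in $Y$. There is an embedding $F\times I\subset Y$, with $F$ a compact connected oriented surface, such that $L$ meets $F\times I$ in $\one$, and $L'$ is obtained from $L$ by replacing $\one$ with a string link $\Phi\geq\one$. Moreover, $F\times I$ is an arbitrarily thin regular neighbourhood of a graph that meets $L$ only in univalent vertices.
\end{lemma}

\begin{proof}
Present $L'$ as in \eqref{eq:forest}. Enclose the discs bounded by $O$ in small disjoint balls that miss $L$. Take the union of these balls with the cores of the bands, and collapse each ball to a point. This gives a graph $\Gamma\subset Y$ that meets $L$ exactly at the feet of the bands on $L$, and these are univalent vertices. Add edges in the complement of $L$ to make $\Gamma$ connected.

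Thicken $\Gamma$ to an embedded orientable surface $F$ that contains $\Gamma$ in its interior and is transverse to $L$. Then $F\times I$ is a regular neighbourhood of $\Gamma$, and meets $L$ in vertical arcs. After an isotopy fixing $L$, all the discs and bands lie in its interior. They turn $\one$ into a string link $\Phi$, and $\Phi\geq\one$ by \eqref{eq:forest}.
\end{proof}

\begin{theorem}\label{thm:reverse}
Let $L'\geq L$ in $Y$. For every $k$ there is a link $L''$ with
\[
L''\geq L' \qquad\text{and}\qquad L''\sim_kL .
\]
\end{theorem}

\begin{proof}
Take $F\times I$ and $\Phi$ from Lemma \ref{lem:local}, and $\Psi$ from Proposition \ref{prop:inverse}. Obtain $L''$ from $L$ by replacing $\one$ with $\Phi\Psi$. Since $\Psi\geq\one$ we have $\Phi\Psi\geq\Phi$, so $L''\geq L'$. Since $\Phi\Psi\sim_k\one$ we have $L''\sim_kL$.
\end{proof}

Observe that both relations are realised inside $F\times I$.

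\begin{theorem}\label{thm:cob}
Let $S\subset Y\times I$ be a cobordism from $L$ to $L_1$, every component of which meets $L$. For every $k$ there is a link $L''\sim_kL$, and a cobordism from $L''$ to $L_1$ that is homeomorphic to $S$ and has no births.
\end{theorem}

\begin{proof}
Take $L'\geq L$ from Lemma \ref{lem:split}, and $L''$ from Theorem \ref{thm:reverse}. Follow the ribbon concordance from $L''$ to $L'$ by the cobordism from $L'$ to $L_1$.
\end{proof}

Taking $S$ to be a concordance gives part (iii) of Theorem A. Taking $Y=S^3$ and $L_1=\emptyset$ gives part (ii).

Many invariants are monotone under ribbon concordance without being concordance invariants. None of them is of finite type.

\begin{corollary}
Let $v$ be a real-valued finite type invariant such that $v(L')\geq v(L)$ whenever $L'\geq L$. Then $v$ is a concordance invariant.
\end{corollary}

\begin{proof}
Let $L'\geq L$, and apply Theorem \ref{thm:reverse} with $k$ greater than the degree of $v$. Then $v(L)=v(L'')\geq v(L')\geq v(L)$, so $v(L')=v(L)$. By Lemma \ref{lem:split}, any two concordant links lie below a common link.
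\end{proof}

\subsection{Locally flat discs}

Two links are \emph{$C_k$-concordant} if they are related by a finite sequence of concordances and $C_k$-moves \cite{MY}. We show that any such sequence can be shortened to two steps.

\begin{lemma}\label{lem:transport}
If $A\geq L$ and $L\sim_kB$, then there is a link $A'$ with $A\sim_kA'\geq B$.
\end{lemma}

\begin{proof}
It is enough to treat a single $C_k$-move from $L$ to $B$. By (C2) it is supported near a tree, and by Lemma \ref{lem:local} the passage from $L$ to $A$ is supported near a graph. By general position the tree and the graph are disjoint. Let $A'$ be the result of making both changes.
\end{proof}

\begin{proposition}\label{prop:ck}
Links $L_0$ and $L_1$ in $Y$ are $C_k$-concordant if and only if $L_0$ is $C_k$-equivalent to a link that is ribbon concordant to $L_1$.
\end{proposition}

\begin{proof}
Write $L_0\to L_1$ if there is a link $A$ with $L_0\sim_kA\geq L_1$. This relation implies $C_k$-concordance. It holds when $L_0\sim_kL_1$, and by Theorem \ref{thm:cob} it holds when $L_0$ and $L_1$ are concordant. It remains to see that it is transitive. Suppose that $L_0\sim_kA\geq L_1$ and $L_1\sim_kB\geq L_2$. Lemma \ref{lem:transport} gives $A'$ with $L_0\sim_kA\sim_kA'\geq B\geq L_2$.
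\end{proof}

We need two results of Conant, Schneiderman and Teichner.
\begin{enumerate}[label=(W\arabic*)]
\item A link in $S^3$ bounds a Whitney tower of degree $k$ in $B^4$ if and only if it is $C_k$-concordant to the unlink \cite{CST2}.
\item The filtration of links by Whitney towers is the same in the smooth and locally flat categories \cite[Section 2]{CST1}. In particular, a topologically slice link bounds smooth Whitney towers of every degree.
\end{enumerate}

\begin{theorem}\label{thm:top}
A link in $S^3$ bounds a Whitney tower of degree $k$ in $B^4$ if and only if it is $C_k$-equivalent to a ribbon link. Hence a topologically slice link is $C_k$-equivalent to a ribbon link for every $k$.
\end{theorem}

\begin{proof}
A link is ribbon exactly when it is ribbon concordant to the unlink. The first statement is therefore (W1) combined with Proposition \ref{prop:ck}. The second follows from (W2).
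\end{proof}

\subsection{Links in thickened surfaces}

Let $\Sigma$ be a closed connected oriented surface. Following Turaev \cite{Tur}, a link $L\subset\Sigma\times I$ is \emph{slice} if it bounds disjoint discs in $M\times I$, for some compact oriented $3$-manifold $M$ with $\partial M=\Sigma$. Equivalently, it is concordant to an unlink in $S^2\times I$.

A Morse function on $M$ presents a concordance as a movie in which the surface may also be stabilised or destabilised. A \emph{destabilisation} is a surgery on the surface along a curve that misses a diagram of the link. A movie made only of isotopies, saddles, deaths and destabilisations is ribbon, as it has no births. It is also descent in the sense of \cite{Rus}, as the genus never increases.

We first simplify $M$. The argument adapts the covering trick that Boden and Nagel \cite{BN} used for classical knots.

\begin{lemma}\label{lem:handlebody}
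A slice link $L\subset\Sigma\times I$ bounds disjoint discs in $H\times I$, for some handlebody $H$ with $\partial H=\Sigma$.
\end{lemma}

\begin{proof}
Let $L$ bound discs in $M\times I$, with $M$ connected. Write $M=M_0\,\#\,N$, where $N$ is closed and $M_0$ is irreducible. Let $\widetilde M$ and $\widetilde M_0$ be the covers of $M$ and $M_0$ that correspond to the image of $\pi_1(\Sigma)$. In each cover $\Sigma$ lifts to a boundary component, which we still call $\Sigma$. The discs are simply connected, so they lift to disjoint discs in $\widetilde M\times I$ with boundary $L$. It is enough to embed $\Sigma\cup\operatorname{int}\widetilde M$ in a handlebody with boundary $\Sigma$.

The manifold $\widetilde M$ is obtained from $\widetilde M_0$ by replacing disjoint balls with simply connected pieces, each of which lifts to the universal cover of $M$. By \cite[Section 2.3]{BN}, the universal cover of a compact oriented $3$-manifold with boundary $S^2$ embeds in $S^3$. Apply this to the double of $M$ with a ball removed, in which $M$ is $\pi_1$-injective. It follows that each piece embeds in $S^3$, and hence in the ball that it replaces. Thus $\widetilde M$ embeds in $\widetilde M_0$.

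Now $\widetilde M_0$ covers a compact irreducible $3$-manifold and has finitely generated fundamental group. So its interior is the interior of a compact irreducible manifold $C$; this is Simon's conjecture, a consequence of geometrisation and tameness \cite[Section 9]{Can}. The surface $\Sigma$ is a component of $\partial C$, and $\pi_1(\Sigma)\to\pi_1(C)$ is onto. Compress $\Sigma$ maximally in $C$. By van Kampen's theorem, each remaining piece of $C$ is attached along a single incompressible surface that carries its fundamental group, so it is a product \cite[Theorem 10.2]{Hem}. Hence $C$ is a compression body with outer boundary $\Sigma$. Filling its other boundary components with handlebodies gives $H$.
\end{proof}

\begin{theorem}\label{thm:virtual}
Let $L\subset\Sigma\times I$ be slice. For every $k$ there is a link $L''\subset\Sigma\times I$ that is $C_k$-equivalent to $L$ in $\Sigma\times I$, and has a ribbon and descent concordance to the unlink.
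\end{theorem}

\begin{proof}
Take $H$ from Lemma \ref{lem:handlebody}, and let
\[
Y=\partial(H\times I)=(H\times\{0\})\cup(\Sigma\times I)\cup(H\times\{1\}).
\]
The slice discs can be made to miss a $1$-dimensional spine of $H\times I$, so they lie in a collar of $Y$. Apply Theorem \ref{thm:cob} in $Y$, with $L_1=\emptyset$. The complement of $\Sigma\times I$ in $Y$ is a neighbourhood of a graph, so we may take the handlebody $F\times I$ of Lemma \ref{lem:local} to lie in $\Sigma\times I$. We obtain a link $L''\subset\Sigma\times I$, which is $C_k$-equivalent to $L$ in $\Sigma\times I$ and bounds ribbon discs in $Y\times I$.

Thus surgery along some bands turns $L''$ into a link $U$ that bounds a union $D$ of disjoint discs in $Y$. By general position again, the bands lie in $\Sigma\times I$. Let $c_1,\dots,c_g\subset\Sigma$ bound a complete system of meridian discs of $H$. Making $D$ transverse to the dual spines, we arrange that it meets $H\times\{0,1\}$ in parallel copies of these meridian discs.

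Each component of $D\cap(\Sigma\times I)$ is then a planar surface. One of its boundary circles is a component of $U$, and the others are copies of the $c_j$ in $\Sigma\times\{0,1\}$. Sweeping across these planar surfaces by saddles and deaths turns $U$ into a link made of parallel copies of the $c_j$, at two heights. After an isotopy this link has a diagram without crossings. Destabilise along further parallel copies of $c_1,\dots,c_g$. What remains is a diagram without crossings on $S^2$, which we remove by deaths.

From $U$ onwards this movie traces out a surface homeomorphic to $D$, so the whole movie traces out one disc for each component of $L''$. Omitting one death on each disc gives the required concordance.
\end{proof}

\section{The Jones polynomial of a slice link}\label{sec:jones}

We determine which algebraic conditions survive the limit $k\to\infty$, and then check that Eisermann's are among them. Throughout, links lie in $S^3$, and
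\[
\Lambda=\Z[q^{\pm1}],\qquad \delta=q+q^{-1}.
\]

\subsection{Passing to the limit}

\begin{definition}[Continuous invariant, closed ideal]
A $\Lambda$-valued link invariant $P$ is \emph{continuous} if $L\sim_kL'$ implies $P(L)\equiv P(L')$ modulo $(q^2-1)^k$. An ideal $\mathfrak a\subset\Lambda$ is \emph{closed} if each of its associated primes lies in a maximal ideal of the form $(p,q-1)$ or $(p,q+1)$, with $p$ a prime number.
\end{definition}

The skein relation writes $J(L_+)-J(L_-)$ as a combination of $J(L_-)$ and $J(L_0)$ with coefficients divisible by $q^2-1$. So $J$ modulo $(q^2-1)^k$ is a finite type invariant of degree less than $k$, and $J$ is continuous by (C3). Passing to a sublink or to a zero-framed cable does not raise the degree of a finite type invariant \cite{Bar}. Hence the Jones polynomials of sublinks and cables are continuous, as are the coloured Jones polynomials. Sums and products of continuous invariants are continuous.

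\begin{proposition}\label{prop:limit}
Let $P$ be continuous and let $\mathfrak a$ be closed. Suppose that for every $k$ the link $L$ is $C_k$-equivalent to a link $R_k$ with $P(R_k)\in\mathfrak a$. Then $P(L)\in\mathfrak a$.
\end{proposition}

\begin{proof}
The class of $P(L)$ in $\Lambda/\mathfrak a$ is divisible by every power of $q^2-1$. By Krull's intersection theorem it is annihilated by some $u\in1+(q^2-1)\Lambda$. As $u(1)=u(-1)=1$, the element $u$ lies in no ideal $(p,q\pm1)$, and so in no associated prime of $\mathfrak a$. Thus $u$ is not a zero divisor on $\Lambda/\mathfrak a$, and the class of $P(L)$ is zero.
\end{proof}

\subsection{Eisermann's conditions}

The next result and its proof are Eisermann's \cite{Eis}. We include the argument because we need it for surfaces that may be disconnected and non-orientable.

\begin{proposition}\label{prop:eis}
If $L$ bounds a ribbon surface $S$ with $\chi(S)>0$, then $\delta^{\chi(S)}$ divides $J(L)$.
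\end{proposition}

\begin{proof}
We may use the Kauffman bracket in place of $J$. It agrees with $J$ up to a unit after the substitution $q=-A^{-2}$, and a split unknot contributes the factor $\delta=-A^2-A^{-2}$. Regard $S$ as a surface immersed in $S^3$ with only ribbon singularities and no closed components. We induct on the number of singularities. If there are none, then at least $\chi(S)$ components of $S$ are embedded discs, and each contributes a factor $\delta$.

Otherwise, choose a ball that meets $S$ in two bands, one passing once through the other. The link meets this ball in the $4$-braid $T=\sigma_2\sigma_1\sigma_3^{-1}\sigma_2^{-1}$. In the braid $X=\sigma_2\sigma_1\sigma_3\sigma_2$ one band passes over the other instead. Substituting $\sigma_j=A+A^{-1}e_j$ in the Temperley--Lieb algebra gives
\begin{align*}
X-T&=(A^2-A^{-2})\,\sigma_2\sigma_1(1-e_3e_2)\\
&=(A^2-A^{-2})\bigl(A^2+e_1+A^{-2}e_2e_1-A^2e_3e_2-e_1e_3e_2-A^{-2}e_2e_1e_3e_2\bigr).
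\end{align*}
The surface $S$ meets the boundary of the ball in four arcs. Together with these arcs, each of the tangles $X$, $1$, $e_2e_1$, $e_3e_2$ and $e_2e_1e_3e_2$ bounds two disjoint discs in the ball, and each of $e_1$ and $e_1e_3e_2$ bounds three. So each of the seven links obtained by replacing $T$ bounds a ribbon surface with fewer singularities, no closed components, and Euler characteristic at least $\chi(S)$. The induction hypothesis applies to all seven.
\end{proof}

\begin{proof}[Proof of Theorem B]
The ideal $(\delta^n)$ is closed, since its only associated prime is $(q^2+1)\subset(2,q-1)$.

Let $L$ bound a smooth surface $S\subset B^4$ without closed components. By Theorem \ref{thm:cob}, for every $k$ it is $C_k$-equivalent to the boundary of a ribbon surface homeomorphic to $S$. Propositions \ref{prop:eis} and \ref{prop:limit} give $J(L)\in(\delta^{\chi(S)})$.

Now let $L=K_1\cup\dots\cup K_n$ be topologically slice. By Theorem \ref{thm:top}, for every $k$ it is $C_k$-equivalent to a ribbon link of $n$ components. The same two propositions give \eqref{eq:E1}. For the congruence, set
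\[
P(L)=J(L)-J(K_1)\cdots J(K_n),\qquad \mathfrak a=\delta^n\cdot(32,\delta).
\]
The invariant $P$ is continuous. For a link that satisfies \eqref{eq:E1}, condition \eqref{eq:E2} says exactly that $P(L)\in\mathfrak a$. By Eisermann's theorem this holds for every ribbon link of $n$ components. The module $\Lambda/\mathfrak a$ is an extension of $\Lambda/(\delta^n)$ by $\Lambda/(32,\delta)$, so its associated primes are among $(q^2+1)$ and $(2,q-1)$. Hence $\mathfrak a$ is closed, and Proposition \ref{prop:limit} gives \eqref{eq:E2}.
\end{proof}

\subsection{Examples}\label{sub:examples}

\subsubsection*{Links with standard zero surgery}
Suppose that zero surgery on an $n$-component link $L$ gives $\#^nS^1\times S^2$. Then $L$ is slice in a homotopy $4$-ball \cite[Proposition 2.3]{GST}, so it is topologically slice by Freedman's theorem. Hence $L$ satisfies \eqref{eq:E1} and \eqref{eq:E2}. This includes all of the potential counterexamples to the Slice-Ribbon and Generalised Property R Conjectures constructed by Gompf, Scharlemann and Thompson \cite{GST}. It follows that Eisermann's conditions can refute neither conjecture, and cannot be used in this way to detect an exotic $4$-ball.

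\subsubsection*{Coloured Jones polynomials}
Let $\varphi_m$ be the $m$-th cyclotomic polynomial, and let $f$ be a product of factors $\varphi_m(q^2)$ in which each $m$ is $1$ or a prime power. Then $(f)$ is closed. Let $P$ be a $\Lambda$-linear combination of coloured Jones polynomials. If $f$ divides $P$ on all ribbon links of $n$ components, then it divides $P$ on all topologically slice links of $n$ components, by Theorem \ref{thm:top} and Proposition \ref{prop:limit}. Suzuki's conditions \cite{Suz1,Suz2} assert that certain such combinations are divisible by products of cyclotomic polynomials. So their factors of prime power order persist for topologically slice links.

\subsubsection*{A limit of the method}
Proposition \ref{prop:limit} fails for ideals that are not closed. Let $Q$ be the square knot. The Alexander polynomial of any knot $K\geq Q$ is divisible by that of $Q$ \cite{Gil}, and so by $\varphi_6(t)$. By Theorem \ref{thm:reverse}, for every $k$ some such $K$ is $C_k$-equivalent to the unknot. The Alexander polynomial is continuous, yet that of the unknot is not divisible by $\varphi_6(t)$. A cyclotomic divisibility condition that separates slice links from ribbon links must therefore involve a root of unity whose order is not a prime power.

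\end{document}
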